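\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}

\title[Vanishing of divisible elements]{Stickelberger elements and the vanishing of divisible elements in the $K$--theory of cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime and let $l$ be a prime not dividing $q(q-1)$. We count the characters $\chi$ modulo $q$ for which $L(-n,\chi)$ is an $l$--adic unit. Burungale and Sun found about $q^{1/2}$ of them. We obtain $q^{1-\epsilon}$, so the exponent is optimal, for all $q$ outside a set of density $\epsilon$ and all $l$ with a number of exceptions bounded independently of $q$. The same lower bound holds for the number of trivial eigenspaces of either parity in the $l$--class group of $\Q(\mu_q)$. When $l$ is at most a small power of $q$, it holds simultaneously for all the groups $div\,K_{2n}(\Q(\mu_q))_l$ and both parities, including the one which corresponds to the Kummer-Vandiver conjecture. These results are unconditional. Under the Generalized Riemann Hypothesis they hold for every fixed odd $l$ and almost all $q\not\equiv1\bmod l$.
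\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd prime, $F:=\Q(\mu_q)$ and $G:=G(F/\Q)=(\Z/q)^\times$. Put $D_0(F):=Cl(\cO_F)$. For $n\geq1$, let $D_n(F):=div\,K_{2n}(F)$ be the finite group of divisible elements in $K_{2n}(F)$. If $l$ is a prime not dividing $q-1$, we put $\cO:=\Z_l[\mu_{q-1}]$ and decompose $D_n(F)_l\otimes\cO$ into eigenspaces $D_n(F)_l^\chi$, indexed by the characters $\chi$ of $G$. Two classical conjectures predict that these eigenspaces are small when $l=q$.

\begin{conjecture}[Kummer-Vandiver]\label{KV}
$D_0(F)_q^\chi=0$ for every even $\chi$.
\end{conjecture}

\begin{conjecture}[Iwasawa]\label{Iw}
$D_0(F)_q^\chi$ is cyclic for every odd $\chi$.
\end{conjecture}

\noindent Banaszak and Popescu \cite{BP} give these conjectures as a main reason for studying divisible elements through special values of $L$--functions. They show that higher Stickelberger elements annihilate $D_n(F)_l$. Hence an eigenspace vanishes as soon as the corresponding $L$--value is an $l$--adic unit, and one is led to ask how often this happens.

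We study this question for $l\nmid q(q-1)$. Such an $l$ is odd. Fix an embedding $\overline\Q\to\overline\Q_l$ and define
\begin{align*}
N_n(q,l)&:=\#\{\chi\neq1\,:\,L(-n,\chi)\in\cO^\times\},\\
V_n^{\pm}(q,l)&:=\#\{\chi\neq1\,:\,\chi(-1)=\pm1,\ D_n(F)_l^\chi=0\}.
\end{align*}
These numbers do not depend on the embedding. For $\chi\ne1$, the value $L(-n,\chi)$ is nonzero exactly when $\chi(-1)=(-1)^{n+1}$. We call this the \emph{critical sign}. The opposite sign is the one which occurs in Conjecture \ref{KV}.

For fixed $l$ and $n$, one expects all three numbers to be asymptotic to $q/2$. If the conductor runs through the powers of a fixed prime, then all but finitely many $L$--values of critical sign are units, by a theorem of Washington \cite{Wa1} (see also \cite{Si}). For prime conductors, the best published bound known to us is the following \cite{BS}.

\begin{theorem}[Burungale-Sun]
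For fixed $l$, $n$ and $\epsilon>0$, one has $N_n(q,l)\gg q^{1/2-\epsilon}$ as $q\to\infty$ with $l\nmid q(q-1)$.
\end{theorem}

\noindent One can also bound the absolute value of the product of the $L$--values, as we do in \S5. This gives $N_n(q,l)\geq q/5$ for all but $O_n(\log q)$ primes $l$. That exceptional set grows with $q$ and could eventually contain every given prime, so the argument says nothing about any fixed $l$.

The purpose of this paper is to reach the exponent $1-\epsilon$ with an exceptional set of bounded size. Densities are natural densities inside the set of primes.

\begin{theorem}\label{main}
Let $0<\epsilon<1$. There are constants $C\geq1$ and $0<\delta<1$, and a set $\mathcal Q$ of primes of lower density at least $1-\epsilon$, such that the following hold for each $q\in\mathcal Q$.
\begin{enumerate}
\item For all but at most $C$ primes $l\leq q^\delta$ not dividing $q-1$, we have
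$$N_n(q,l),\ V_n^+(q,l),\ V_n^-(q,l)\ \geq\ q^{1-\epsilon}\qquad\text{for every }n\geq0.$$
\item Let $0\leq n\leq q-2$. For all but at most $C(n+1)$ primes $l\nmid q(q-1)$, we have $N_n(q,l)\geq q^{1-\epsilon}$, and $V_n^\pm(q,l)\geq q^{1-\epsilon}$ for the critical sign.
\item For all but at most $C$ primes $l\nmid q(q-1)$, at least $q^{1-\epsilon}$ even eigenspaces and at least $q^{1-\epsilon}$ odd eigenspaces of $Cl(\cO_F)_l$ vanish.
\end{enumerate}
\end{theorem}

\noindent For a fixed prime $l$ we obtain the next two results.

\begin{corollary}\label{fixed}
Let $0<\epsilon<1$. All but finitely many primes $l$ have the following property. The primes $q\not\equiv0,1\bmod l$ which satisfy the inequalities of Theorem \ref{main}(1) form a set of upper density at least $1-\epsilon$.
\end{corollary}

\begin{theorem}\label{GRH}
Let $l$ be any odd prime and $0<\epsilon<1$. Assume the Riemann Hypothesis for the zeta functions of the fields $\Q(\mu_t,l^{1/t})$, $t\geq1$. Then the inequalities of Theorem \ref{main}(1) hold for all primes $q\not\equiv0,1\bmod l$ outside a set of density zero.
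\end{theorem}

The proof has three steps.

{\bf Step 1.} We write $L(-n,\chi)$ modulo $l$ as a Fourier coefficient of a piecewise linear function $f$ on $\Z/q$ (Lemma \ref{fourier}). A unit $L$--value kills one eigenspace by \cite{BP}, and it kills an eigenspace of non-critical sign by duality (Proposition \ref{vanishing}).

{\bf Step 2.} Let $R=r_1\cdots r_k$ be the product of the large prime factors of $q-1$. We take a $k$--fold multiplicative difference of $f$ along elements of orders $r_1,\dots,r_k$, and show that it is nonzero modulo $l$ for a suitable choice of these elements. This yields a unit $L$--value at a character whose order is divisible by $R$. Its Frobenius conjugates supply at least $\ord_R(l)$ unit values, where $\ord_R(l)$ is the order of $l$ modulo $R$ (Theorem \ref{orbit}).

{\bf Step 3.} We show that, for most $q$, only boundedly many small primes $l$ satisfy $\ord_R(l)<q^{1-\epsilon}$ (Proposition \ref{orders}).

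The use of Frobenius conjugates, and of equidistribution to cross exactly one discontinuity, comes from Washington \cite{Wa1} and Ferrero-Washington \cite{FW}. For conductors $q=2r+1$ with $r$ prime, conjugates were used in the study of the parity of class numbers, see \cite{Es}. The difference operator of Step 2 is what allows a typical factorization of $q-1$. Step 3 combines a counting argument of Matthews \cite{Ma} with estimates of the kind used by Kurlberg and Pomerance \cite{KP}. The idea of working with several bases at once goes back to the work of Gupta and Murty \cite{GM} on primitive roots.

We do not prove Conjectures \ref{KV} and \ref{Iw}. For $l=q$ the Frobenius acts trivially on the characters, and the method gives nothing. We also do not obtain a positive proportion of the characters, and without the Riemann Hypothesis we cannot name the exceptional primes in Corollary \ref{fixed}.

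\section{Basic facts about Stickelberger elements}

In \S\S2--4, $q$ is an odd prime and $l\nmid q(q-1)$. The ring $\cO$ is unramified over $\Z_l$. We write $\F:=\cO/l$, and $\omega$ denotes the Teichm\"uller character modulo $l$.

Let $\sigma_a\in G$ correspond to $a\bmod q$, and let $\zeta_q(a,s)$ be the partial zeta function of this class. The $n$--th Stickelberger element is
$$\Theta_n(b,q):=(b^{n+1}-\sigma_b)\sum_{a\in(\Z/q)^\times}\zeta_q(a,-n)\,\sigma_a^{-1}.$$
It lies in $\Z[G]$ if $b>0$ is prime to $q\,w_{n+1}(F)$, where $w_{n+1}(F)$ is the order of $H^0(F,\Q/\Z(n+1))$. For $\chi\neq1$ we have
\begin{equation}\label{eigen}
\chi^{-1}(\Theta_n(b,q))=(b^{n+1}-\chi(b)^{-1})\,L(-n,\chi).
\end{equation}

For $x\in\Z/q$, let $\langle x\rangle$ be its representative in $\{0,\dots,q-1\}$. For $1\leq c\leq l-1$, put $x_c:=c\,l^{-1}\in\Z/q$. For $j\geq0$, define $f_j:\Z/q\to\Z$ by
$$f_j(x):=\sum_{c=1}^{l-1}c^{\,j}\,\langle x-x_c\rangle .$$

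\begin{lemma}\label{fourier}
Let $\chi\neq1$ and $j\geq0$. Then $L(-j,\chi)\in\cO$ and
$$(1-\chi(l)l^j)\,L(-j,\chi)\equiv-\frac{\chi(l)}{q}\sum_{x\in G}\chi(x)f_j(x)\pmod l.$$
In particular, if $j\geq1$ is divisible by $l-1$, then
\begin{equation}\label{kummer}
L(-j,\chi)\equiv(1-\chi(l))\,L(0,\chi)\pmod l.
\end{equation}
\end{lemma}

\begin{proof}
Put
$$\beta:=\frac1{ql}\sum_{0<a<ql,\ l\nmid a}a\,\chi(a)\,\omega(a)^j.$$
If $\chi(-1)=(-1)^j$, then $L(-j,\chi)=0$, and the substitution $a\mapsto ql-a$ shows that $\beta=0$. Otherwise $\chi\omega^{j+1}$ is even, of conductor $q$ or $ql$. Its $l$--adic $L$--function takes the value $(1-\chi(l)l^j)L(-j,\chi)$ at $-j$ and the value $-\beta$ at $0$. These two values are $l$--integral and congruent modulo $l$, by \cite[Theorem 5.11 and Corollary 5.13]{Wa2}. Thus in both cases
$$(1-\chi(l)l^j)L(-j,\chi)\equiv-\beta\pmod l,$$
and $L(-j,\chi)\in\cO$ for $j\geq1$. Also $L(0,\chi)=-q^{-1}\sum_{a=1}^{q-1}a\chi(a)$ lies in $\cO$.

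Now write $a=c+li$ with $1\leq c\leq l-1$ and $0\leq i<q$. Since $\sum_i\chi(c+li)=0$, the substitution $x=i+x_c$ gives
$$\beta=\frac1q\sum_c\omega(c)^j\sum_i i\,\chi(c+li)=\frac{\chi(l)}q\sum_c\omega(c)^j\sum_{x\in G}\chi(x)\langle x-x_c\rangle .$$
The first congruence follows from $\omega(c)\equiv c\bmod l$. The second follows because $f_j\equiv f_0\bmod l$ when $l-1$ divides $j$.
\end{proof}

The function $f_j$ is linear apart from jumps at the points $x_c$, and these points are well separated. We write $\|t\|$ for the distance from $t\in\R/\Z$ to $0$.

\begin{lemma}\label{jumps}
Put $A_j:=\sum_{c=1}^{l-1}c^{\,j}$.
\begin{enumerate}
\item For $x\in\Z/q$ and an integer $0<u<q$, we have
$$f_j(x+u)-f_j(x)=A_ju-q\sum_{c\,:\,x_c\in\{x+1,\dots,x+u\}}c^{\,j}.$$
\item If $q\geq2l$ and $c\neq c'$, then $\|(x_c-x_{c'})/q\|\geq1/(2l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $\langle x+u-x_c\rangle-\langle x-x_c\rangle$ is $u-q$ if $x_c\in\{x+1,\dots,x+u\}$, and it is $u$ otherwise. This proves (1).

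Let $z$ be any integer representing $x_c-x_{c'}$. Then $lz\equiv c-c'\bmod q$. We have $lz\neq c-c'$ because $0<|c-c'|<l$. Hence $|lz|\geq q-l\geq q/2$, which proves (2).
\end{proof}

\section{Basic facts about divisible elements}

We use two known results. The first is Stickelberger's theorem for $n=0$. For $n\geq1$ it is the last corollary of \cite[\S4.3]{BP}.

\begin{theorem}\label{annih}
Let $n\geq0$ and let $b>0$ be prime to $ql\,w_{n+1}(F)$. Then $\Theta_n(b,q)$ annihilates $D_n(F)_l$.
\end{theorem}

The second is the cohomological description of divisible elements, due to Schneider \cite{Sch} and Banaszak \cite{Ba} (see also \cite{We}). For $n\geq1$, the Pontryagin dual of $D_n(F)_l$ is naturally isomorphic to
$$\ker\Bigl(H^1(F,\Q_l/\Z_l(-n))\longrightarrow\prod_vH^1(F_v,\Q_l/\Z_l(-n))\Bigr).$$
For $n=0$, class field theory identifies the dual with the everywhere unramified classes in $H^1(F,\Q_l/\Z_l)$. Put
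$$W_{\chi,n}:=(\cO\otimes\Q_l/\Z_l)(-n)\otimes\chi .$$
Since $l\nmid[F:\Q]$, for $n\geq1$ the dual of $D_n(F)_l^\chi$ is the group of everywhere locally trivial classes in $H^1(\Q,W_{\chi,n})$. Let $S:=\{l,q,\infty\}$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. For every $n\geq0$, the dual of $D_n(F)_l^\chi$ embeds in $H^1(G_S,W_{\chi,n})$.

Part (2) of the next proposition is a form of Leopoldt's reflection principle.

\begin{proposition}\label{vanishing}
Let $\chi\neq1$ and $j\geq0$, and assume that $L(-j,\chi)\in\cO^\times$.
\begin{enumerate}
\item $D_j(F)_l^{\chi^{-1}}=0$.
\item If $j\geq1$, then $D_n(F)_l^\chi=0$ for every $n\geq0$ with $n\equiv-j-1\bmod(l-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $b$ as in Theorem \ref{annih}, with $b\equiv1\bmod l$ and $\chi(b)\neq1$. The root of unity $\chi(b)$ has order prime to $l$, so the right side of \eqref{eigen}, with $n=j$, is a unit. This unit annihilates $D_j(F)_l^{\chi^{-1}}$.

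(2) Put $M:=W_{\chi^{-1},j}[l]=\F(\chi^{-1}\omega^{-j})$. Its Cartier dual is
$$M^*=\F(\chi\omega^{j+1})=W_{\chi,n}[l].$$
Both modules are ramified at $q$, so neither has invariants over $\Q_q$ or over $\Q$. We also have $H^0(\Q_l,M)=0$. Otherwise $l-1$ would divide $j$ and $\chi(l)=1$, and \eqref{kummer} would show that $L(-j,\chi)$ is not a unit. By local duality, $H^2(\Q_v,M^*)=0$ for $v=l,q$. The same holds for $v=\infty$, as $l$ is odd.

Let $\Sha^i(G_S,\,\cdot\,)$ denote the classes which are trivial at all places in $S$. The map $H^1(\Q,M)\to H^1(\Q,W_{\chi^{-1},j})$ is injective. For $v\notin S$, the unramified subgroup of $H^1(\Q_v,W_{\chi^{-1},j})$ is zero, since the module is divisible and the Frobenius acts by the scalar $\chi(v)^{-1}v^{-j}\neq1$. Hence $\Sha^1(G_S,M)$ embeds in the dual of $D_j(F)_l^{\chi^{-1}}$, which is zero by (1). Poitou-Tate duality \cite[Ch.~VIII, \S6]{NSW} gives $\Sha^2(G_S,M^*)=0$. Therefore $H^2(G_S,M^*)=0$.

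Since $L(-j,\chi)\neq0$, we have $\chi(-1)=(-1)^{j+1}$, so complex conjugation acts trivially on $M^*$. Tate's global Euler characteristic formula \cite[Ch.~VIII, \S7]{NSW} now gives $H^1(G_S,M^*)=0$. This group surjects onto $H^1(G_S,W_{\chi,n})[l]$. Hence $H^1(G_S,W_{\chi,n})=0$, and so $D_n(F)_l^\chi=0$.
\end{proof}

\section{Construction of characters of large order}

Let $k\geq1$ and let $r_1,\dots,r_k$ be distinct primes dividing $q-1$. Throughout this section we assume that
\begin{equation}\label{large}
r_i>k\,(67\cdot2^k\,l^2)^{2^k}\qquad\text{for all }i.
\end{equation}
Put
$$R:=r_1\cdots r_k,\qquad B:=33\cdot2^k\,l^2,\qquad \rho:=\frac1{16\,l}.$$
Note that $q>B>2l$. Let $H_i\subset G$ be the subgroup of order $r_i$. Given elements $h_i\in H_i$ and a subset $I\subseteq\{1,\dots,k\}$, we write $h_I:=\prod_{i\in I}h_i$.

\subsection{Choosing the multipliers}

\begin{lemma}\label{generic}
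There are $h_i\in H_i$ such that $\sum_Ia_Ih_I\not\equiv0\bmod q$ for every nonzero vector $(a_I)_I$ of integers with $|a_I|\leq B$.
\end{lemma}

\begin{proof}
As $B<q$, each such vector gives a nonzero polynomial $\sum_Ia_I\prod_{i\in I}X_i$ over $\Z/q$, of degree at most one in each variable. By induction on $k$, a polynomial of this kind vanishes on a proportion at most $\sum_i1/r_i$ of $H_1\times\cdots\times H_k$. There are fewer than $(2B+1)^{2^k}$ vectors, and \eqref{large} gives $(2B+1)^{2^k}\sum_i1/r_i<1$.
\end{proof}

We fix such elements $h_i$.

\begin{lemma}\label{dense}
For every $(\tau_I)_I\in(\R/\Z)^{2^k}$ there is $x\in\Z/q$ such that
$$\|h_Ix/q-\tau_I\|<\rho\qquad\text{for all }I.$$
\end{lemma}

\begin{proof}
Let $\Phi(t):=\sum_{|a|<B}(1-|a|/B)e^{2\pi iat}$ be the Fej\'er kernel. It is nonnegative, and
$$\int_0^1\Phi(t)\,dt=1,\qquad\int_0^1(1-\cos2\pi t)\,\Phi(t)\,dt=\frac1B.$$
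Consider the trigonometric polynomial
$$P\bigl((t_I)_I\bigr):=\Bigl(8\rho^2-\sum_I(1-\cos2\pi t_I)\Bigr)\prod_I\Phi(t_I).$$
It has degree at most $B$ in each variable, and its constant term is
$$8\rho^2-\frac{2^k}B=\frac1{32\,l^2}-\frac1{33\,l^2}>0.$$
Substitute $t_I=h_Ix/q-\tau_I$ and average over $x\in\Z/q$. By Lemma \ref{generic}, only the constant term survives. So $P$ is positive for some $x$. For this $x$ and every $I$ we get $8\|t_I\|^2\leq1-\cos2\pi t_I<8\rho^2$.
\end{proof}

\subsection{A unit $L$--value and its conjugates}

\begin{proposition}\label{one}
For every $j\geq1$ there is a character $\chi$ of $G$, of order divisible by $R$, such that $L(-j,\chi)\in\cO^\times$.
\end{proposition}

\begin{proof}
Define $g:\Z/q\to\Z$ by
$$g(x):=\sum_I(-1)^{|I|}f_j(h_Ix).$$
We first show that $g$ is not identically zero modulo $l$. By Lemma \ref{dense} there are $y,z,z'\in\Z/q$ such that the following hold in $\R/\Z$:
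\begin{align*}
h_Iy/q&\in(2\rho,4\rho)&&\text{for all }I,\\
(h_Iz-x_1)/q&\in(0,2\rho)&&\text{for all }I,\\
(h_Iz'-x_1)/q&\in(0,2\rho)&&\text{for all }I\neq\emptyset,\\
(z'-x_1)/q&\in(-2\rho,0).
\end{align*}
Put $u_I:=\langle h_Iy\rangle$. By Lemma \ref{jumps}(2), each $x_c/q$ with $c\neq1$ is at distance at least $8\rho$ from $x_1/q$.

After division by $q$, the set $\{h_Iz+1,\dots,h_Iz+u_I\}$ lies in $x_1/q+(0,6\rho)$. So it contains none of the points $x_c$. The same is true with $z'$ in place of $z$ if $I\neq\emptyset$. The remaining set $\{z'+1,\dots,z'+u_\emptyset\}$ contains $x_1$, because $u_\emptyset>2\rho q$. After division by $q$ it lies in $x_1/q+(-2\rho,4\rho)$, so it contains no other $x_c$. Lemma \ref{jumps}(1) therefore gives
\begin{align*}
g(z+y)-g(z)&=A_j\sum_I(-1)^{|I|}u_I,\\
g(z'+y)-g(z')&=A_j\sum_I(-1)^{|I|}u_I-q.
\end{align*}
Since $l\neq q$, the function $g$ is nonzero modulo $l$ at some point. This point lies in $G$, as $g(0)=0$.

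The order of $G$ is prime to $l$, so Fourier inversion holds over $\F$. Hence there is a character $\chi$ for which
$$\sum_{x\in G}\chi(x)g(x)=\prod_{i=1}^k\bigl(1-\chi(h_i)^{-1}\bigr)\cdot\sum_{x\in G}\chi(x)f_j(x)$$
is nonzero modulo $l$. In particular $\chi(h_i)\neq1$ for every $i$, so $R$ divides the order of $\chi$. By Lemma \ref{fourier}, $L(-j,\chi)$ is a unit.
\end{proof}

\begin{theorem}\label{orbit}
Let $l\nmid q(q-1)$, and let $r_1,\dots,r_k$ be distinct prime divisors of $q-1$ satisfying \eqref{large}. Then, for every $n\geq0$,
$$N_n(q,l),\ V_n^+(q,l),\ V_n^-(q,l)\ \geq\ \ord_R(l).$$
\end{theorem}

\begin{proof}
Let $j\geq1$ and let $\chi$ be given by Proposition \ref{one}. Since $f_j$ has integer values,
$$\sum_{x\in G}\chi(x)^lf_j(x)\equiv\Bigl(\sum_{x\in G}\chi(x)f_j(x)\Bigr)^l\pmod l.$$
By Lemma \ref{fourier}, $L(-j,\chi^{l^a})$ is a unit for all $a\geq0$. The order of $\chi$ is divisible by $R$, so at least $\ord_R(l)$ of the characters $\chi^{l^a}$ are distinct. Thus $N_j(q,l)\geq\ord_R(l)$ for all $j\geq1$. By \eqref{kummer} we also have $N_0(q,l)\geq N_{l-1}(q,l)$.

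The bound on $V_n^\pm(q,l)$ for the critical sign now follows from Proposition \ref{vanishing}(1). For the other sign, choose $j\geq1$ with $j\equiv-n-1\bmod(l-1)$. Each $\chi$ counted by $N_j(q,l)$ has $\chi(-1)=(-1)^{j+1}=(-1)^n$, and $D_n(F)_l^\chi=0$ by Proposition \ref{vanishing}(2).
\end{proof}

\section{Multiplicative orders and proofs of the main results}

In this section $p,q,r,t$ denote primes and $x$ is a large real number. We use two standard sieve bounds \cite[Ch.~3]{HR}. The first is the Brun-Titchmarsh inequality
$$\pi(x;a,1)\ll\frac{x}{\varphi(a)\log(x/a)}\qquad(1\leq a<x).$$
The second is
\begin{equation}\label{sieve}
\#\{r\leq x/a\,:\,ar+1\text{ is prime}\}\ll\frac{x}{\varphi(a)(\log x)^2}\qquad(1\leq a\leq x^{1/2}).
\end{equation}
Both implied constants are absolute. Let $s_y(a)$ be the largest divisor of $a$ which has no prime factor greater than $y$.

\begin{lemma}\label{smooth}
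For $2\leq y\leq z^{1/2}$ we have $\sum_{p\leq z}\log s_y(p-1)\ll\pi(z)\log y$.
\end{lemma}

\begin{proof}
The sum equals $\sum_{t\leq y}\sum_{a\geq1}\pi(z;t^a,1)\log t$. By Brun-Titchmarsh, the terms with $t^a\leq z^{1/2}$ contribute $O(\pi(z)\log y)$. The other terms have $a\geq2$. By the trivial bound $\pi(z;t^a,1)\leq z/t^a$, they contribute $O(z^{3/4}\log z)$.
\end{proof}

\begin{proposition}\label{orders}
Let $0<\epsilon<1$. There are constants $0<\delta_0<\eta\leq1/4$ and $C_0$ with the following properties. For a prime $q\leq x$, let $R$ be the product of the primes $r>x^\eta$ which divide $q-1$.
\begin{enumerate}
\item If $x$ is large, then for all but at most $\epsilon\pi(x)$ primes $q\leq x$, there are at most $C_0$ primes $l\leq x^{\delta_0}$ with $\ord_R(l)<x^{1-\epsilon}$.
\item Fix $l$ and assume the hypothesis of Theorem \ref{GRH}. If $x$ is large, then $\ord_R(l)\geq x^{1-\epsilon}$ for all but at most $\epsilon\pi(x)$ primes $q\leq x$.
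\end{enumerate}
\end{proposition}

\begin{proof}
We discard primes $q$ in four stages.

\smallskip\noindent{\it (a) The factors of $q-1$.}
By Lemma \ref{smooth}, there are $O(\eta\epsilon^{-1}\pi(x))$ primes $q\leq x$ with $s_{x^\eta}(q-1)>x^{\epsilon/4}$. Summing \eqref{sieve} over $a\leq x^\eta$ shows that $q-1$ has a prime factor greater than $x^{1-\eta}$ for only $O(\eta\pi(x))$ primes $q\leq x$. There are $o(\pi(x))$ primes $q\leq x$ such that $q-1<x^{1-\epsilon/4}$, or such that $r^2\mid q-1$ for some $r>x^\eta$. We fix $\eta$ so small that, for large $x$, all these primes together number at most $\epsilon\pi(x)/3$, and we discard them.

Put $J:=(x^\eta,x^{1-\eta}]$. For each remaining $q$ we have
$$R=r_1\cdots r_k\geq x^{1-\epsilon/2},\qquad r_i\in J,\qquad k\leq1/\eta.$$
By Brun-Titchmarsh, every set $\mathcal R$ of primes in $J$ satisfies
\begin{equation}\label{transfer}
\#\{q\leq x\,:\,r\mid q-1\text{ for some }r\in\mathcal R\}\ll\frac{\pi(x)}\eta\sum_{r\in\mathcal R}\frac1r.
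\end{equation}

\smallskip\noindent{\it (b) The small factors of the $r_i-1$.}
Put $y:=x^\gamma$ with $0<\gamma\leq\eta/2$. Cover $J$ by $O(\log x)$ dyadic intervals and apply Lemma \ref{smooth} to each of them. We get
$$\sum_{r\in J}\frac{\log s_y(r-1)}r\ll\frac\gamma\eta\log x .$$
Hence the primes $r\in J$ with $s_y(r-1)>x^{\epsilon\eta/4}$ have reciprocal sum $O(\gamma\epsilon^{-1}\eta^{-2})$. By \eqref{transfer}, we can fix $\gamma$ so small that such an $r$ divides $q-1$ for at most $\epsilon\pi(x)/3$ primes $q\leq x$. We discard these primes. From now on, implied constants may depend on $\epsilon$.

\smallskip\noindent{\it (c) The large factors of the $r_i-1$.}
Suppose that $t^2$ divides $\prod_i(r_i-1)$ for some $t>y$. Then $q-1$ is divisible by a prime congruent to $1$ modulo $t^2$, or by two distinct primes congruent to $1$ modulo $t$. The number of such $q\leq x$ is at most
$$x\sum_{t>y}\Bigl(\frac{1+\log x}{t^2}+\frac{(1+\log x)^2}{t^2}\Bigr)=o(\pi(x)),$$
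and we discard them. For a remaining $q$, let $T$ be the product of the primes $t>y$ which divide $\prod_i(r_i-1)$. There are at most $1/\gamma$ such primes. For large $x$ we have
\begin{equation}\label{T}
T=\prod_{i=1}^k\frac{r_i-1}{s_y(r_i-1)}\geq2^{-k}\,x^{1-\epsilon/2}\,x^{-k\epsilon\eta/4}\geq x^{1-\epsilon}.
\end{equation}

\smallskip\noindent{\it (d) Power residues.}
Put $m:=\lceil3/\gamma\rceil$ and $\delta_0:=\gamma/(3m)$. Call a prime $r\in J$ \emph{bad} if some $m$ distinct primes $l_1,\dots,l_m\leq x^{\delta_0}$ generate a subgroup of $(\Z/r)^\times$ of order at most $r/y$.

Let $x^\eta\leq z\leq x^{1-\eta}$ and put $H:=(2z/y)^{1/m}$, so that $1\leq H\leq x^{1/m}$. Suppose that $r\in(z,2z]$ is bad. There are more than $2z/y$ integer vectors in $[0,H]^m$, so two of the corresponding products of powers of the $l_i$ agree modulo $r$. Thus $r$ divides the numerator of
$$l_1^{a_1}\cdots l_m^{a_m}-1$$
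for some nonzero vector $(a_i)$ with $|a_i|\leq H$. This numerator is nonzero, of absolute value at most $x^{\delta_0mH}\leq x^H$. It therefore has at most $H/\eta$ prime factors in $J$. Summing over the choices of the $l_i$ and the $a_i$, we find that the number of bad primes in $(z,2z]$ is at most
$$x^{\delta_0m}\,(3H)^m\,\frac H\eta\ll z\,x^{\delta_0m-\gamma+1/m}\leq z\,x^{-\gamma/3}.$$
So the bad primes have reciprocal sum $o(1)$. By \eqref{transfer}, only $o(\pi(x))$ primes $q\leq x$ have a bad prime dividing $q-1$. We discard them. In total, at most $\epsilon\pi(x)$ primes have been discarded when $x$ is large.

Let $q$ be a remaining prime and let $t\mid T$, say $t\mid r_i-1$. The $t$--th powers in $(\Z/r_i)^\times$ form a subgroup of order less than $r_i/y$. As $r_i$ is not bad, this subgroup contains fewer than $m$ primes $l\leq x^{\delta_0}$. For every other prime $l\leq x^{\delta_0}$, the order of $l$ modulo $r_i$ is divisible by $t$. Consequently $T$ divides $\ord_R(l)$ for all but at most $C_0:=m/\gamma$ primes $l\leq x^{\delta_0}$. Together with \eqref{T}, this proves (1).

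\smallskip
For (2), only stage (d) changes. Under the stated hypothesis, $\ord_r(l)\geq r/\log r$ for all but $o(\pi(z))$ primes $r\leq z$, by Erd\H os and Murty \cite{EM}. The exceptions in $J$ have reciprocal sum $o(1)$. By \eqref{transfer} we may assume that none of them divides $q-1$. For large $x$, the subgroup generated by $l$ in $(\Z/r_i)^\times$ then has index at most $\log x<y$. Hence $T$ divides $\ord_R(l)$, and we conclude by \eqref{T}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eta$, $\delta_0$ and $C_0$ from Proposition \ref{orders}, and put
$$\delta:=\min\{\delta_0,\ \eta\,2^{-1/\eta-2}\},\qquad C:=C_0+10/\delta.$$
Let $\mathcal Q$ be the set of odd primes for which (1)--(3) hold with these constants. It suffices to show that, for large $x$, every $q\leq x$ which is not exceptional in Proposition \ref{orders}(1) and exceeds $x^{1/2}$ belongs to $\mathcal Q$. Fix such a $q$ and write $R=r_1\cdots r_k$, so that $k\leq1/\eta$.

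(1) Let $l\leq q^\delta$ and $l\nmid q-1$. For large $x$ we have
$$k\,(67\cdot2^k\,l^2)^{2^k}\ll x^{2^{k+1}\delta}\leq x^{\eta/2},$$
while $r_i>x^\eta$. Thus \eqref{large} holds. With at most $C_0$ exceptions $l$, we have $\ord_R(l)\geq q^{1-\epsilon}$. In particular $k\geq1$, and Theorem \ref{orbit} gives the required inequalities.

(2) By (1) and Proposition \ref{vanishing}(1), it remains to bound $N_n(q,l)$ for $l>q^\delta$. Let $\chi\neq1$ have the critical sign. In terms of the Bernoulli polynomial $B_{n+1}(X)$,
$$L(-n,\chi)=-\frac{q^n}{n+1}\sum_{a=1}^{q-1}\chi(a)B_{n+1}(a/q).$$
By the theorem of von Staudt and Clausen, $\alpha_\chi:=q\,(n+1)\,(n+2)!\,L(-n,\chi)$ is an algebraic integer, and it is nonzero. The functional equation and the bound $|L(n+1,\overline\chi)|\leq2+\log q$ give
$$|L(-n,\chi)|=\frac{2\,n!\,q^{n+1/2}}{(2\pi)^{n+1}}\,|L(n+1,\overline\chi)|\leq q^{2n+1}.$$
As $n+2\leq q$, we obtain $|\alpha_\chi|\leq q^{3n+5}$. So $\Pi:=\prod_\chi\alpha_\chi$ is a nonzero rational integer with $|\Pi|\leq q^{(3n+5)q/2}$. Therefore at most $(6n+10)/\delta$ primes $l>q^\delta$ satisfy $v_l(\Pi)\geq q/4$.

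Let $l>q^\delta$ be any other prime not dividing $q(q-1)$. Every $\alpha_\chi$ lies in the unramified ring $\cO$, and each $\chi$ with $L(-n,\chi)\notin\cO^\times$ contributes at least $1$ to $v_l(\Pi)$. Since $q$ is large,
$$N_n(q,l)\geq\frac{q-3}2-\frac q4\geq\frac q5\geq q^{1-\epsilon}.$$

(3) Again only the primes $l>q^\delta$ remain. The class number $h$ of $F$ satisfies $h\leq q^{2q}$, by the general bound of \cite[Theorem 6.5]{Le}. So at most $8/\delta$ primes $l>q^\delta$ satisfy $v_l(h)\geq q/4$. The $\cO$--module $Cl(\cO_F)_l\otimes\cO$ has length $v_l(h)$. For every other $l>q^\delta$ not dividing $q(q-1)$, it therefore has fewer than $q/4$ nonzero eigenspaces. Hence $V_0^\pm(q,l)\geq q/5\geq q^{1-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
Apply Theorem \ref{main} with $\epsilon/3$ in place of $\epsilon$. Suppose that the conclusion fails for $s$ distinct primes $l_1,\dots,l_s>1+3/\epsilon$. For large $x$ and each $i$, at least $\epsilon\pi(x)$ primes $q\leq x$ lie outside the set attached to $l_i$ in the corollary. Such a prime $q$ satisfies at least one of the following conditions:
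\begin{itemize}
\item $q\notin\mathcal Q$;
\item $q\equiv1\bmod l_i$;
\item $q^\delta<l_i$;
\item $l_i$ is one of the at most $C$ exceptions for $q$ in Theorem \ref{main}(1).
\end{itemize}
Sum over $i$, divide by $\pi(x)$ and let $x\to\infty$. We get $s\epsilon\leq s\epsilon/3+s\epsilon/3+C$, so $s\leq3C/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GRH}]
Let $0<\epsilon'\leq\epsilon$ and apply Proposition \ref{orders}(2) with $\epsilon'$. Since $l$ is fixed and $k\leq1/\eta$, condition \eqref{large} holds for large $x$. By Theorem \ref{orbit}, the primes $q\not\equiv0,1\bmod l$ for which the inequalities fail have upper density at most $\epsilon'$. Now let $\epsilon'\to0$.
\end{proof}

\end{document}
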